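\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\setlist[enumerate]{label=(\arabic*),leftmargin=2.2em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\girth}{\operatorname{girth}}
\newcommand{\restr}{\mathbin{\upharpoonright}}
\newcommand{\Rt}{\widetilde R}

\title[Not measure equivalent to a group]
{Not every measured equivalence relation is measure equivalent to a group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

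\begin{abstract}
Feldman and Moore asked whether every ergodic probability measure preserving equivalence relation is generated by a free action of a countable group. The known counterexamples leave open whether freeness can always be restored by passing to an extension, or by allowing the acting group to be locally compact.

We show that it cannot. We construct an ergodic relation $R$ no extension of which has a proper cocycle into any locally compact Polish group. In particular, $R$ is not measure equivalent to any group. Moreover, every Borel homomorphism from $R$ to the orbit relation of a free action of such a group is trivial almost everywhere, so the universal countable Borel equivalence relation does not reduce to a free action of a locally compact group. The proof uses Chen's scheme of a random marked group and a transposition of coordinates, with superrigidity replaced by a count of finite graphs.
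\end{abstract}

\maketitle

\section{Introduction}

In this paper, \emph{locally compact groups} are Polish, and they include the countable discrete groups. A \emph{p.m.p.\ relation} is a countable Borel equivalence relation on a standard probability space whose measure is invariant. Two such relations are \emph{stably isomorphic} if they have isomorphic restrictions to sets of positive measure.

Feldman and Moore showed that every p.m.p.\ relation is the orbit relation of an action of a countable group, and asked whether, in the ergodic case, the action can be taken to be free~\cite{FM}. Furman gave the first counterexamples~\cite{Furman}. Popa~\cite{Popa} and Hjorth~\cite{Hjorth} found relations that are not even stably isomorphic to free ones. In the Borel setting, Thomas proved that the universal countable Borel equivalence relation $E_\infty$ does not reduce to a free action of a countable group~\cite{Thomas}. Chen recently proved that, for equivalence of random generics, every Borel homomorphism to such an action is trivial almost everywhere~\cite{Chen}.

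Two forms of the question survive these results, and to our knowledge neither has been answered. The first allows an extension. An \emph{extension} of a p.m.p.\ relation $R$ is a p.m.p.\ relation $\Rt$ with a measure preserving Borel map between the underlying spaces that sends almost every $\Rt$-class bijectively onto an $R$-class. The relation $R$ is \emph{measure equivalent} to a countable group $\Gamma$ if some extension of $R$ is stably isomorphic to the orbit relation of a free p.m.p.\ action of $\Gamma$. When $R$ itself comes from a free action, this is measure equivalence of groups. Is every ergodic p.m.p.\ relation measure equivalent to a group?

The second form enlarges the class of groups. By a theorem of Kechris, the orbit relation of a Borel action of a locally compact group is Borel bireducible with a countable Borel equivalence relation~\cite{KechrisSections}. Is every countable Borel equivalence relation Borel reducible to a \emph{free} action of a locally compact group?

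Cocycle superrigidity, on which the earlier results rest, is not suited to either question. It is a property of particular actions, and need not pass to their extensions. Also, the targets allowed in Popa's theorem have invariant neighborhood bases, which excludes groups such as $\operatorname{SL}_2(\mathbb R)$ and the automorphism group of a regular tree of degree at least three.

We answer both questions negatively, with one example. A \emph{cocycle} of $E$ into $L$ is a Borel map $\alpha\colon E\to L$ with $\alpha(z,z')\alpha(z',z'')=\alpha(z,z'')$. It is \emph{proper} if, for each compact $C\subseteq L$ and almost every $z$, only finitely many $z'$ satisfy $\alpha(z,z')\in C$. A \emph{homomorphism} from $E$ to $F$ is a map that sends $E$-related points to $F$-related points. It is \emph{trivial} if it sends a conull set into one $F$-class.

\begin{theorem}\label{thm:main}
There is an ergodic p.m.p.\ relation $R$ on a nonatomic probability space, generated by finitely many transformations, such that the following hold for every locally compact group $L$.
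\begin{enumerate}
\item No restriction of an extension of $R$ to a Borel set of positive measure has a proper cocycle into $L$.
\item Let $F$ be the orbit relation of a Borel action of $L$ with compact stabilizers, and let $A$ be a Borel set of positive measure. Then every Borel homomorphism from $R\restr A$ to $F$ is trivial.
\end{enumerate}
\end{theorem}

A \emph{cross section} for a Borel action $L\curvearrowright Y$ is a Borel set $Y_0$ that meets every orbit and for which some identity neighborhood $V$ satisfies $Vy\cap Y_0=\{y\}$ for all $y\in Y_0$. If $L$ is countable, one may take $Y_0=Y$.

\begin{corollary}\label{cor:me}
Let $E$ be the orbit relation of a free Borel action of a locally compact group, restricted to a cross section. No positive-measure restriction of an extension of $R$ has an injective Borel homomorphism into $E$. In particular, $R$ is not measure equivalent to any countable group.
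\end{corollary}

A countable Borel equivalence relation is \emph{weakly universal} if every countable Borel equivalence relation has a countable-to-one Borel homomorphism into it. Examples are $E_\infty$ and Turing equivalence.

\begin{corollary}\label{cor:universal}
No weakly universal countable Borel equivalence relation is Borel reducible to the orbit relation of a Borel action of a locally compact group with compact stabilizers.
\end{corollary}

The plan of the proof is due to Chen~\cite{Chen}. A point is a pair $(x,u)$ of reals. The first coordinate selects a marked group $G_x$ from a large family, and the second carries the Bernoulli shift of $G_x$. Whatever target group is named, almost every $G_x$ is incompatible with it, so homomorphisms are trivial on almost every vertical line. Adding the transposition $(x,u)\mapsto(u,x)$ and applying Fubini's theorem makes them trivial globally.

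In Chen's argument, incompatibility means that $G_x$ does not embed in the target, and Popa's theorem is what turns a cocycle into an embedding. We need an incompatibility that can be read off from the cocycle itself. Using a theorem of Osajda~\cite{Osajda}, we put an infinite sequence of random finite graphs into the Cayley graph of $G_x$. Such a graph, on $n$ vertices, carries about $n\log n$ bits of information. A cocycle maps it into $L$ so that most edges have bounded length, and a map of this kind is described by $O(n)$ bits. The map must therefore crush a fixed proportion of the vertices into a bounded set. This works for every measure preserving action of $G_x$. No superrigidity is used, even in the discrete case.

The comparison of exponential and factorial counts comes from the study of twin-width. Cayley graphs have only exponentially many finite subgraphs of each size~\cite{BGKTW}, and Bonnet, Geniet, Tessera and Thomass\'e combined a count of this kind with Osajda's theorem to build a group of infinite twin-width~\cite{BGTT}. See also Hume~\cite{Hume} for groups that do not coarsely embed in one another, and Mendel and Naor~\cite{MN} for the expansion of random graphs relative to other metric spaces. We need a version that tolerates a positive proportion of uncontrolled edges, and we prove it directly.

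At the end we draw two more consequences. No locally compact group contains all finitely generated groups as measure subgroups (Corollary~\ref{cor:groups}), and Chen's theorem holds for locally compact targets (Corollary~\ref{cor:generics}).

\section{Preliminaries}

We write $\mu$ for coin-tossing measure on $2^\omega$. If $G$ has a finite symmetric generating set $S$, its Cayley graph has the edges $\{h,hs\}$, where $h\in G$ and $s\in S$. The Bernoulli shift of a countably infinite group $G$ is its action on $2^G$ with the uniform product measure. This action is free almost everywhere. It is also mixing, and hence ergodic.

Every Borel action of a Polish group is Borel isomorphic to a continuous action on a Polish space~\cite[Theorem~5.2.1]{BK}. For a locally compact group the orbit relation is then $F_\sigma$, and in particular Borel.

Let $E$ be a countable Borel equivalence relation and $L$ a locally compact group. A \emph{compact-valued cocycle} of $E$ into $L$ is a Borel set $T\subseteq E\times L$ whose sections $T(z,z')$ are nonempty and compact, and satisfy
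\[
 T(z,z')^{-1}=T(z',z),\qquad T(z,z')\,T(z',z'')\subseteq T(z,z'').
\]
A cocycle is the case where all sections are singletons. If $L$ acts on $Y$ with compact stabilizers and $f$ is a Borel homomorphism from $E$ to the orbit relation, then
\begin{equation}\label{eq:transporter}
 T(z,z')=\{l\in L: l\cdot f(z')=f(z)\}
\end{equation}
is a compact-valued cocycle.

\begin{lemma}\label{lem:retraction}
Let $E$ be a p.m.p.\ relation on $(Z,\zeta)$, let $A\subseteq Z$ be Borel, and let $B$ be its saturation. There is a Borel map $\rho\colon B\to A$ with $\rho(z)\mathrel Ez$ for all $z\in B$. If $\alpha$ is a proper cocycle of $E\restr A$, then $(z,z')\mapsto\alpha(\rho(z),\rho(z'))$ is a proper cocycle of $E\restr B$.
\end{lemma}

\begin{proof}
The map $\rho$ exists by the Lusin--Novikov theorem~\cite[Theorem~18.10]{Kechris}. Invariance of $\zeta$ gives
\[
 \int_A|\rho^{-1}(z)|\,d\zeta(z)=\zeta(B)\leq1,
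\]
so almost every fiber of $\rho$ is finite. Saturations of null sets are null. Thus, for a fixed compact $C$, almost every class $[z]_E\subseteq B$ has two properties: all fibers of $\rho$ in it are finite, and each of its points $w\in A$ has only finitely many $w'$ with $\alpha(w,w')\in C$. Properness follows.
\end{proof}

Our groups come from the following theorem. Osajda's conclusion is stronger, since his embeddings are isometric. See also the account in~\cite{BGTT}.

\begin{theorem}[Osajda~\cite{Osajda}]\label{thm:Osajda}
Let $(H_k)_{k\in\omega}$ be finite connected graphs of uniformly bounded degree. Suppose that the ratios $\diam(H_k)/\girth(H_k)$ are bounded, that $12\leq\girth(H_k)<\infty$, and that
\[
 \girth(H_{k+1})\geq\girth(H_k)+6
\]
for all $k$. Then there is a group with a finite generating set whose Cayley graph contains a copy of every $H_k$ as a subgraph.
\end{theorem}

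The transposition enters through a lemma of Chen~\cite[Lemma~2.3]{Chen}. We include the short proof of the case we need.

\begin{lemma}\label{lem:symmetrization}
Let $F$ be a Borel equivalence relation on $Y$, and let $f\colon2^\omega\times2^\omega\to Y$ be a Borel map with $f(x,u)\mathrel Ff(u,x)$ for all $x,u$. Suppose that, for almost every $x$, the map $f(x,\cdot)$ sends a conull set into one $F$-class. Then $f$ sends a conull set into one $F$-class.
\end{lemma}

\begin{proof}
By Fubini's theorem, almost every quadruple $(x,u,x',u')$ satisfies
\[
 f(x,u)\mathrel Ff(x,x')\mathrel Ff(x',x)\mathrel Ff(x',u').
\]
Fix a pair $(x',u')$ for which this is true of almost every $(x,u)$.
\end{proof}

\section{A random family of marked groups}

Fix an integer $g\geq2$ and put $n=16^g$. Let $T_n$ be the tree on $\{1,\dots,n\}$ in which each $i\geq2$ is joined to $\lfloor i/2\rfloor$. We obtain a random graph $H$ from $T_n$ by adding $n$ edges, one at a time. At each step, call a vertex \emph{available} if it lies on at most three of the edges added so far. Among all ordered pairs of available vertices whose distance in the current graph is at least $g$, choose one uniformly, and join its two vertices. Let $e_1,\dots,e_n$ be the ordered pairs chosen.

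\begin{lemma}\label{lem:graph}
The process never gets stuck, and each sequence $(e_1,\dots,e_n)$ occurs with probability at most $(8/n^2)^n$. The graph $H$ is connected, has $2n-1$ edges and degree at most $7$, and satisfies
\[
 \diam(H)\leq8g,\qquad g+1\leq\girth(H)\leq16g+1.
\]
\end{lemma}

\begin{proof}
The tree has degree at most $3$, and no vertex receives more than four added edges. The added edges have at most $2n$ endpoints in all, so at least $n/2$ vertices are available at each step. The number of vertices at distance less than $g$ from a given one is at most $7^g\leq n/4$. Hence there are always at least $(n/2)(n/4)$ pairs to choose from. This proves the first sentence.

The tree has depth $4g$, which bounds the diameter. Every cycle of $H$ contains an added edge. The endpoints of the last such edge were at distance at least $g$ when it was added, so the cycle has length at least $g+1$. Finally, a connected graph with a cycle has girth at most twice its diameter plus one.
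\end{proof}

Let $Y$ be a graph, possibly infinite, with a base vertex $o$, in which every ball of radius $1$ has at most $d$ vertices. Put
\[
 \delta_d=\frac1{d\,(96d)^2}.
\]
Say that $H$ \emph{spreads in $Y$} if there are a set $B$ of at most $n/8$ edges of $H$ and a map $\varphi$ from the vertices of $H$ to those of $Y$ such that
\begin{enumerate}[label=(\alph*)]
\item the endpoints of each edge of $H\setminus B$ have equal or adjacent images;
\item the least vertex of each component of $H\setminus B$ is sent to $o$;
\item in each component of $H\setminus B$, at most $\delta_dn$ vertices share any one image.
\end{enumerate}

\begin{lemma}\label{lem:count}
The probability that $H$ spreads in $Y$ is at most $2^{-n}$.
\end{lemma}

\begin{proof}
We count the sequences $(e_1,\dots,e_n)$ whose graph spreads. Given one, fix witnesses $B$ and $\varphi$, and extend the forest $T_n\setminus B$ to a forest $\Phi\subseteq H\setminus B$ with the same components as $H\setminus B$. Since $T_n\setminus B$ has $|B\cap T_n|+1$ components, $\Phi$ uses at most $|B\cap T_n|$ added edges. Let $I$ be the set of $i$ for which the edge $e_i$ belongs to $B$ or to $\Phi$. Then $|I|\leq|B|\leq n/8$.

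Now specify the following data in order.
\begin{enumerate}
\item The set $B\cap T_n$. There are at most $2^n$ choices.
\item For each $i$, whether $e_i$ lies in $B$, in $\Phi$, or in neither. There are at most $3^n$ choices.
\item The pairs $e_i$ with $i\in I$. There are at most $n^{2|I|}$ choices. At this point $\Phi$ is determined.
\item The map $\varphi$. By (a) and (b), it can be built outward along $\Phi$ from the least vertex of each component, with at most $d$ options at each vertex. So there are at most $d^n$ choices.
\item The pairs $e_i=(v,w)$ with $i\notin I$. The vertex $w$ lies in the component of $v$, and $\varphi(w)$ lies in the ball of radius $1$ about $\varphi(v)$. By (c), each pair has at most $n\cdot d\delta_dn$ possible values.
\end{enumerate}
Because $d\delta_d\leq1$ and $n-|I|\geq n/2$, the number of sequences is at most
\[
 (6d)^n\,n^{2n}\,(d\delta_d)^{n/2}.
\]
By Lemma~\ref{lem:graph}, their total probability is at most $(48d)^n(d\delta_d)^{n/2}=2^{-n}$.
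\end{proof}

Put $g_k=17^{k+1}$ and $n_k=16^{g_k}$. Run the process independently with $g=g_k$ for each $k\in\omega$. Let $\Omega$ be the space of the resulting sequences of graphs, a product of finite sets, and let $\mathbb P$ be their law. Since $g_{k+1}+1\geq(16g_k+1)+6$, Lemma~\ref{lem:graph} shows that every sequence in $\Omega$ satisfies the hypotheses of Theorem~\ref{thm:Osajda}.

Let $F_r$ be the free group of rank $r$, and let $\mathcal N_r\subseteq2^{F_r}$ be the compact space of its normal subgroups. For $N\in\mathcal N_r$, we equip $F_r/N$ with the images of the free generators and their inverses.

\begin{lemma}\label{lem:family}
There are an integer $r$ and Borel maps
\[
 x\longmapsto(H^x_k)_{k\in\omega}\in\Omega,\qquad x\longmapsto N_x\in\mathcal N_r
\]
on $2^\omega$ such that
\begin{enumerate}
\item the image of $\mu$ under the first map is at most a constant multiple of $\mathbb P$;
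\item for all $x$ and $k$, the Cayley graph of $G_x=F_r/N_x$ contains a copy of $H^x_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Whether a given finite connected graph occurs in the Cayley graph of $F_r/N$ depends only on a finite ball about the identity, so it is a clopen condition on $N$. Hence the set
\[
 P_r=\{((H_k)_k,N): \text{every $H_k$ occurs in the Cayley graph of $F_r/N$}\}
\]
is compact, and so is its projection $\Omega_r\subseteq\Omega$. By Theorem~\ref{thm:Osajda}, the sets $\Omega_r$ cover $\Omega$. Fix $r$ with $\mathbb P(\Omega_r)>0$, and a Borel map $2^\omega\to\Omega_r$ that carries $\mu$ to the normalized restriction of $\mathbb P$. Let $N_x$ be the lexicographically least point of the corresponding section of $P_r$, for a fixed enumeration of $F_r$. This is a Borel function of $x$.
\end{proof}

We keep this family for the rest of the paper. Each $G_x$ is infinite, by (2).

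Now let $L$ be a locally compact group. Fix a compact symmetric identity neighborhood $U\subseteq L$, and put $Q=U^4$. Call $x$ \emph{good for $L$} if for every compact symmetric $K\subseteq L$ there is $\delta>0$ such that the following holds for all sufficiently large $k$:
\begin{quote}
If $\psi$ maps the vertices of $H^x_k$ into $L$, and $\psi(v)^{-1}\psi(w)\in K$ for all but at most $n_k/8$ edges $\{v,w\}$, then there is a set $W$ of at least $\delta n_k$ vertices with $\psi(v)^{-1}\psi(w)\in Q$ for all $v,w\in W$.
\end{quote}

\begin{lemma}\label{lem:good}
For each locally compact group $L$, almost every $x$ is good for $L$.
\end{lemma}

\begin{proof}
There are compact symmetric sets $K_0\subseteq K_1\subseteq\cdots$ containing $1$ such that every compact subset of $L$ lies in one of them. So it suffices to treat a single compact symmetric set $K$ containing $1$.

Let $D\subseteq L$ be maximal among the sets containing $1$ for which the translates $aU$, $a\in D$, are pairwise disjoint. By maximality, there is a map $p\colon L\to D$ with $p(1)=1$ and $p(l)^{-1}l\in U^2$ for all $l$. Let $Y$ be the graph on $D$, with base vertex $1$, in which distinct $a,b$ are adjacent when $a^{-1}b\in U^2KU^2$. For $b$ in the ball of radius $1$ about $a$, the sets $bU$ are disjoint subsets of $aU^2KU^3$. Comparing left Haar measures gives a bound $d$ on the size of these balls, independent of $a$.

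By Lemma~\ref{lem:count}, the Borel--Cantelli lemma and Lemma~\ref{lem:family}(1), for almost every $x$ only finitely many of the graphs $H^x_k$ spread in $Y$. Suppose that $H^x_k$ does not spread, and let $\psi$ be as in the definition of goodness. Let $B$ be the set of exceptional edges. For a vertex $v$, let $v_*$ be the least vertex in its component of $H^x_k\setminus B$, and put
\[
 \varphi(v)=p\bigl(\psi(v_*)^{-1}\psi(v)\bigr).
\]
Condition (b) is clear. If $v$ and $w$ lie in the same component, then
\[
 \varphi(v)^{-1}\varphi(w)\in U^2\,\psi(v)^{-1}\psi(w)\,U^2,
\]
which gives (a). So (c) fails: some component contains a set $W$ of more than $\delta_dn_k$ vertices on which $\varphi$ is constant. For $v,w\in W$, the last display gives $\psi(v)^{-1}\psi(w)\in U^4=Q$.
\end{proof}

\section{Bernoulli shifts in a second coordinate}

The next proposition takes the place of superrigidity. It applies to every measure preserving action of a good group.

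\begin{proposition}\label{prop:return}
Let $x$ be good for $L$, and let $G=G_x$ act on a standard probability space $(Z,\zeta)$ by measure preserving Borel maps. Let $T$ be a compact-valued cocycle of the orbit relation into $L$, and put
\[
 q(\gamma)=\zeta\bigl(\{z:T(z,\gamma z)\cap Q\neq\emptyset\}\bigr).
\]
Then there is $\eta>0$ such that $q(\gamma)\geq\eta$ for infinitely many $\gamma\in G$.
\end{proposition}

\begin{proof}
The subsets of $Z$ that occur below are Boolean combinations of analytic sets, and hence measurable. Let $S$ be the given generating set of $G$. Since the sections of $T$ are compact, there is a compact symmetric $K\subseteq L$ with
\[
 \zeta\bigl(\{z:T(z,s^{-1}z)\not\subseteq K\}\bigr)\leq\tfrac1{32}
 \qquad\text{for all }s\in S.
\]
Let $\delta$ be given by goodness for this $K$. Take $k$ large, write $n=n_k$, and regard $H=H^x_k$ as a subgraph of the Cayley graph of $G$, with vertex set $V\subseteq G$.

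Call an edge $\{h,hs\}$ of $H$ \emph{bad at $z$} if
\[
 T(h^{-1}z,s^{-1}h^{-1}z)\not\subseteq K.
\]
This does not depend on the order of the endpoints, because $K$ is symmetric. Since $h^{-1}$ preserves $\zeta$, each edge is bad on a set of measure at most $1/32$. There are fewer than $2n$ edges. By Markov's inequality, the set $Z_k$ of points at which at most $n/8$ edges are bad has measure at least $1/2$.

Fix $z\in Z_k$, and choose $\psi(h)\in T(z,h^{-1}z)$ for each $h\in V$. For all $h,h'\in V$ we have
\[
 \psi(h)^{-1}\psi(h')\in T(h^{-1}z,h'^{-1}z).
\]
In particular, $\psi(h)^{-1}\psi(h')\in K$ along every edge that is not bad at $z$. By goodness, $T(h^{-1}z,h'^{-1}z)$ meets $Q$ for at least $\delta^2n^2$ pairs $(h,h')\in V^2$.

For a fixed pair $(h,h')$, the set of $z$ at which $T(h^{-1}z,h'^{-1}z)$ meets $Q$ has measure $q(h'^{-1}h)$. Integrating over $Z_k$ therefore gives
\[
 \sum_{h,h'\in V}q(h'^{-1}h)\geq\tfrac12\delta^2n^2.
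\]
Put $\eta=\delta^2/4$. If only finitely many elements $\gamma$, say $c$ of them, had $q(\gamma)\geq\eta$, then the sum would be at most $cn+\tfrac14\delta^2n^2$. This is impossible for large $k$.
\end{proof}

For the Bernoulli shift, mixing turns this into triviality of homomorphisms.

\begin{proposition}\label{prop:bernoulli}
Let $x$ be good for $L$, and let $F$ be the orbit relation of a Borel action $L\curvearrowright Y$ with compact stabilizers. Then every Borel homomorphism from the orbit relation of the Bernoulli shift of $G_x$ to $F$ is trivial.
\end{proposition}

\begin{proof}
We may assume that $Y$ is Polish and the action is continuous. Since $Q$ is compact, the set
\[
 C=\{(y,y'):y\in Q\cdot y'\}
\]
is closed in $Y^2$. Let $f$ be the homomorphism, let $\zeta$ be Bernoulli measure, and put $\lambda=f_*\zeta$. Apply Proposition~\ref{prop:return} to the compact-valued cocycle~\eqref{eq:transporter}. We obtain $\eta>0$ and distinct elements $\gamma_j\in G_x$ such that the law $\lambda_j$ of $(f(z),f(\gamma_jz))$ satisfies $\lambda_j(C)\geq\eta$.

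By mixing, $\lambda_j(A\times A')\to\lambda(A)\lambda(A')$ for all Borel $A,A'\subseteq Y$. The open set $Y^2\setminus C$ is a countable disjoint union of Borel rectangles, so Fatou's lemma gives
\[
 \lambda^2(Y^2\setminus C)\leq\liminf_j\lambda_j(Y^2\setminus C)\leq1-\eta.
\]
Thus $\lambda^2(C)>0$, and by Fubini's theorem some $L$-orbit has positive $\lambda$-measure. Its preimage under $f$ is shift-invariant, and hence conull by ergodicity.
\end{proof}

We can now define $R$. List the elements of $G_x$ in the order in which they first appear along a fixed enumeration of $F_r$. This identifies $G_x$ with $\omega$, in a way that is Borel in $x$, and so transfers the Bernoulli shift of $G_x$ to $(2^\omega,\mu)$. For $\gamma\in F_r$, write $\gamma\cdot_xu$ for the image of $u\in2^\omega$ under the coset $\gamma N_x$. On
\[
 (X,m)=(2^\omega\times2^\omega,\mu\times\mu),
\]
define
\[
 \gamma(x,u)=(x,\gamma\cdot_xu),\qquad\tau(x,u)=(u,x).
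\]
These are measure preserving Borel bijections. Let $R$ be the p.m.p.\ relation generated by $\tau$ and the $r$ free generators of $F_r$.

\section{Cocycles and homomorphisms into locally compact groups}

\begin{lemma}\label{lem:ergodic}
The relation $R$ is ergodic.
\end{lemma}

\begin{proof}
Let $f$ be the indicator function of an invariant Borel set. It is symmetric, and each $f(x,\cdot)$ is constant almost everywhere, because the Bernoulli shift of $G_x$ is ergodic. Apply Lemma~\ref{lem:symmetrization}, with equality as $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a locally compact group $L$.

(1) Let $\Rt$ be an extension of $R$ on $(\widetilde X,\widetilde m)$, with factor map $\pi$. After removing an invariant null set, we may assume that $\pi$ is bijective on every class. Suppose that some positive-measure restriction of $\Rt$ has a proper cocycle into $L$. By Lemma~\ref{lem:retraction}, there are an invariant Borel set $Z$ of positive measure and a proper cocycle $\alpha$ of $\Rt\restr Z$ into $L$. Let $\zeta$ be the normalized restriction of $\widetilde m$ to $Z$.

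For $\gamma\in F_r$ and $z\in Z$, let $\gamma z$ be the unique point in the class of $z$ that lies over $\gamma\pi(z)$. This defines a Borel action of $F_r$. It preserves $\zeta$, since its orbits lie inside $\Rt$-classes. Let $\xi(z)$ be the first coordinate of $\pi(z)$. The map $\xi$ is $F_r$-invariant, and $N_x$ acts trivially on $\xi^{-1}(x)$. Thus $G_x$ acts on $\xi^{-1}(x)$.

Disintegrate
\[
 \zeta=\int\zeta_x\,d\theta(x),\qquad\theta=\xi_*\zeta.
\]
The measure $\theta$ is absolutely continuous with respect to $\mu$. Hence we can choose $x$ with all of the following properties, since each of them holds $\theta$-almost everywhere:
\begin{enumerate}[label=(\roman*)]
\item $x$ is good for $L$;
\item $\zeta_x$ is a $G_x$-invariant probability measure on $\xi^{-1}(x)$;
\item for $\zeta_x$-almost every $z$, the points $\gamma z$, $\gamma\in G_x$, are distinct;
\item for $\zeta_x$-almost every $z$, only finitely many $z'$ satisfy $\alpha(z,z')\in Q$.
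\end{enumerate}
Here (i) is Lemma~\ref{lem:good}, (ii) follows from uniqueness of the disintegration, (iii) holds because Bernoulli shifts are free almost everywhere, and (iv) is properness.

By Proposition~\ref{prop:return}, there is $\eta>0$ such that infinitely many of the sets
\[
 \{z:\alpha(z,\gamma z)\in Q\},\qquad\gamma\in G_x,
\]
have $\zeta_x$-measure at least $\eta$. The set of points that belong to infinitely many of them then has measure at least $\eta$. This contradicts (iii) and (iv).

(2) Let $f$ be a Borel homomorphism from $R\restr A$ to $F$. The saturation $B$ of $A$ is conull, by Lemma~\ref{lem:ergodic}. Take $\rho\colon B\to A$ as in Lemma~\ref{lem:retraction}, and let $f'$ equal $f\circ\rho$ on $B$ and a constant off $B$. Then $f'$ is a Borel homomorphism from $R$ to $F$, and $f'(a)\mathrel Ff(a)$ for all $a\in A$. So it suffices to show that $f'$ is trivial.

For each $x$, the map $f'(x,\cdot)$ is a homomorphism from the orbit relation of the Bernoulli shift of $G_x$ to $F$. By Lemma~\ref{lem:good} and Proposition~\ref{prop:bernoulli}, it is trivial for almost every $x$. Since $\tau$ is one of the generators of $R$, we also have $f'(x,u)\mathrel Ff'(u,x)$ for all $x,u$. Lemma~\ref{lem:symmetrization} completes the proof.
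\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:me}]
Let $Y_0$ be the cross section, with associated neighborhood $V$. For $y\mathrel Ey'$, let $\alpha(y,y')$ be the unique element of $L$ that sends $y'$ to $y$. This is a Borel cocycle. Choose an identity neighborhood $V_1$ with $V_1V_1^{-1}\subseteq V$. Each set $V_1ly$ contains at most one point of $Y_0$. If $C$ is compact, then finitely many sets $V_1l$ cover $C^{-1}$, so $C^{-1}y\cap Y_0$ is finite. Thus, for every $y\in Y_0$, only finitely many $y'$ have $\alpha(y,y')\in C$.

The pullback of $\alpha$ along an injective Borel homomorphism is therefore proper, and Theorem~\ref{thm:main}(1) applies. A measure equivalence between $R$ and a countable group would provide such a homomorphism, with $Y_0$ the whole space.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:universal}]
Let $f$ be a countable-to-one Borel homomorphism from $R$ to a countable Borel equivalence relation $E$, and suppose that $f'$ is a Borel reduction of $E$ to such an orbit relation. By Theorem~\ref{thm:main}(2), the preimage of some orbit under $f'\circ f$ is conull. That preimage is also the preimage under $f$ of one $E$-class, so it is countable. But $m$ has no atoms.
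\end{proof}

\begin{remark}
Benjamini, Lyons and Schramm proved that every unimodular random tree of bounded degree is the cluster of the root in an invariant percolation on a regular tree~\cite{BLS}. The corresponding statement fails for general unimodular networks in the sense of~\cite{AL}. Take the bounded degree graph on $X$ given by the generators of $R$, and mark each vertex with itself. The component of a random point is a unimodular network. It is not the cluster of the identity in any invariant random marked graph on a countable group, however long the edges may be. Otherwise, after adding independent labels to make the action free, the cluster relation would be an extension of $R$ contained in the orbit relation of a free action. Corollary~\ref{cor:me} excludes this.
\end{remark}

We close with the two consequences announced in the introduction. Call a countable group $G$ a \emph{measure subgroup} of $L$ if the orbit relation of some free p.m.p.\ action of $G$ has a proper cocycle into $L$. This holds if $G$ is a discrete subgroup of $L$. By Lemma~\ref{lem:retraction}, it also holds if $G$ is measure equivalent to one.

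\begin{corollary}\label{cor:groups}
Given countably many locally compact groups, there is a finitely generated group that is a measure subgroup of none of them. In particular, some finitely generated group is not a measure subgroup of any finitely presented group.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:good}, some $x$ is good for all of the given groups. Let $\alpha$ be a cocycle of a free p.m.p.\ action of $G_x$ into one of them. By Proposition~\ref{prop:return}, there is a set of positive measure each of whose points $z$ satisfies $\alpha(z,\gamma z)\in Q$ for infinitely many $\gamma$. So $\alpha$ is not proper.
\end{proof}

Finally, let $M$ be a countable transitive model of enough of ZFC to carry out the construction of $R$ and the basic theory of random forcing. Following Smythe~\cite{Smythe}, let $E^{\mathbb B}_M$ relate two reals $w,w'$ that are random over $M$ when $M[w]=M[w']$. For discrete $L$ and free actions, the following is Chen's theorem~\cite[Theorem~1.1]{Chen}.

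\begin{corollary}\label{cor:generics}
Let $A$ be a positive-measure Borel set of reals random over $M$, and let $F$ be the orbit relation of a Borel action of a locally compact group with compact stabilizers. Then every Borel homomorphism from $E^{\mathbb B}_M\restr A$ to $F$ is trivial.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:family} inside $M$, and interpret the resulting Borel codes in the universe. The two conclusions of that lemma remain true: the first is a family of inequalities between measures of Borel sets coded in $M$, and the second is a $\Pi^1_1$ statement. Nothing else about the family was used. Hence the relation $R$ built from these codes satisfies Theorem~\ref{thm:main} for all $L$, whether or not $L$ belongs to $M$.

Identify $X$ with $2^\omega$ by interleaving. The generators of $R$ and their inverses are measure preserving Borel maps coded in $M$. They therefore send each real $w$ that is random over $M$ to a random real generating the same model $M[w]$. Thus $R\restr A\subseteq E^{\mathbb B}_M\restr A$, and Theorem~\ref{thm:main}(2) applies.
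\end{proof}

\begin{thebibliography}{99}

\bibitem{AL}
D.~Aldous and R.~Lyons, \emph{Processes on unimodular random networks}, Electron. J. Probab. \textbf{12} (2007), 1454--1508.

\bibitem{BK}
H.~Becker and A.~S. Kechris, \emph{The descriptive set theory of Polish group actions}, London Math. Soc. Lecture Note Ser., vol.~232, Cambridge University Press, 1996.

\bibitem{BLS}
I.~Benjamini, R.~Lyons and O.~Schramm, \emph{Unimodular random trees}, Ergodic Theory Dynam. Systems \textbf{35} (2015), 359--373.

\bibitem{BGKTW}
\'E.~Bonnet, C.~Geniet, E.~J. Kim, S.~Thomass\'e and R.~Watrigant, \emph{Twin-width II: small classes}, Comb. Theory \textbf{2} (2022), no.~2.

\bibitem{BGTT}
\'E.~Bonnet, C.~Geniet, R.~Tessera and S.~Thomass\'e, \emph{Twin-width VII: groups}, arXiv:2204.12330.

\bibitem{Chen}
J.~Z. Chen, \emph{Equivalence of random generics is not essentially free}, arXiv:2608.21706.

\bibitem{FM}
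J.~Feldman and C.~C. Moore, \emph{Ergodic equivalence relations, cohomology, and von Neumann algebras. I}, Trans. Amer. Math. Soc. \textbf{234} (1977), 289--324.

\bibitem{Furman}
A.~Furman, \emph{Orbit equivalence rigidity}, Ann. of Math. (2) \textbf{150} (1999), 1083--1108.

\bibitem{Hjorth}
G.~Hjorth, \emph{Countable Borel equivalence relations, Borel reducibility, and orbit equivalence}, Proceedings of the 10th Asian Logic Conference, World Scientific, 2010.

\bibitem{Hume}
D.~Hume, \emph{A continuum of expanders}, Fund. Math. \textbf{238} (2017), 143--152.

\bibitem{KechrisSections}
A.~S. Kechris, \emph{Countable sections for locally compact group actions}, Ergodic Theory Dynam. Systems \textbf{12} (1992), 283--295.

\bibitem{Kechris}
A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics, vol.~156, Springer, 1995.

\bibitem{MN}
M.~Mendel and A.~Naor, \emph{Expanders with respect to Hadamard spaces and random graphs}, Duke Math. J. \textbf{164} (2015), 1471--1548.

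\bibitem{Osajda}
D.~Osajda, \emph{Small cancellation labellings of some infinite graphs and applications}, Acta Math. \textbf{225} (2020), 159--191.

\bibitem{Popa}
S.~Popa, \emph{Cocycle and orbit equivalence superrigidity for malleable actions of $w$-rigid groups}, Invent. Math. \textbf{170} (2007), 243--295.

\bibitem{Smythe}
I.~B. Smythe, \emph{Equivalence of generics}, Arch. Math. Logic \textbf{61} (2022), 795--812.

\bibitem{Thomas}
S.~Thomas, \emph{Popa superrigidity and countable Borel equivalence relations}, Ann. Pure Appl. Logic \textbf{158} (2009), 175--189.

\end{thebibliography}

\end{document}
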